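\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\P{\mathbb P}\def\U{\mathbb U}\def\F{\mathbb F}
\def\O{\mathcal O}\def\cL{\mathcal L}\def\cA{\mathcal A}\def\cB{\mathcal B}
\def\cF{\mathcal F}\def\cV{\mathcal V}\def\cH{\mathcal H}\def\fH{\mathfrak H}
\def\one{\mathbf 1}\def\bW{\mathbf W}\def\la{\lambda}\def\Om{\Omega}
\def\Orl{\operatorname{Orl}}\def\ch{\operatorname{ch}}\def\ev{\operatorname{ev}}
\def\DMF{\operatorname{DMF}}\def\Db{\operatorname{D^b}}

\begin{document}
\title{\textbf{Landau--Ginzburg correspondence for Fano, Calabi--Yau and general type complete intersections via matrix factorizations}}
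\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Zhao proved that the genus-$0$ Landau--Ginzburg/Calabi--Yau correspondence for two cubics in $\P^5$ is induced by Orlov's equivalence. We extend this to every quasi-smooth weighted complete intersection, without the Calabi--Yau condition, and to every genus. In general Orlov's functor is the projection of a semiorthogonal decomposition. We show that it induces the unique linear map matching the $I$-functions of the two phases asymptotically in a suitable sector. We then show that the curve-counting theory decomposes in all genera as the category does: the larger phase is the Givental transform of the sum of the smaller phase and one rank-one theory for each exceptional object.
\end{abstract}
\tableofcontents

\section{Introduction}

The Landau--Ginzburg/Calabi--Yau (LG/CY) correspondence compares curve counts on a Calabi--Yau complete intersection with those of a Landau--Ginzburg model built from its equations. In Witten's picture \cite{Wit} the two sides are GIT quotients of one linear action. The same variation of GIT produces functors between categories of matrix factorizations, and Herbst--Hori--Page \cite{HHP} predicted that these functors govern the correspondence. This was proved by Chiodo--Iritani--Ruan \cite{CIR} for Gorenstein Calabi--Yau hypersurfaces. Zhao \cite{Zhao} proved it for two cubics in $\P^5$, on a subcategory generated by Koszul factorizations. Both results are in genus $0$.

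The two quotients and the functors exist without the Calabi--Yau condition, although the two sides then have different sizes. We show that the functors still govern the correspondence, in every genus.

\subsection{The problem}
Let $Z\subset\P(w_1,\dots,w_N)$ be a quasi-smooth complete intersection, cut out by $W_1,\dots,W_r$ of degrees $d_1,\dots,d_r$. The two quotients are
\[
X_+=\bigoplus_j\O_{\P(w)}(-d_j),\qquad X_-=\bigoplus_i\O_{\P(d)}(-w_i),
\]
each with the potential $W=\sum p_jW_j$. Put $\kappa=\sum w_i-\sum d_j$. The category $\DMF(X_+,W)$ of graded matrix factorizations is $\Db(Z)$. If $\kappa\ge0$, it has a semiorthogonal decomposition into $\DMF(X_-,W)$ and $\kappa$ line bundles $\O_Z(j)$. The projections
\[
\Orl_l\colon\DMF(X_+,W)\to\DMF(X_-,W)
\]
are indexed by $l\in\Z$ \cite{Orl,BFK}. If $\kappa\le0$, the roles of $X_+$ and $X_-$ are exchanged. We state our results for $\kappa\ge0$. They hold for $\kappa\le0$ after this exchange (Remark \ref{sym}).

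\subsection{Curve-counting theories}
We use the gauged linear sigma model of Fan--Jarvis--Ruan \cite{FJR} with stability $0+$, which exists for all weights and degrees. It gives state spaces $H_\pm$ of compact type and classes $\Om^\pm_{g,n}$ on $\overline{\mathcal M}_{g,n}$, depending on a Novikov variable $e^s$. In genus $0$ it gives fundamental solutions $L_\pm$ and hypergeometric series $\fH^\pm_\gamma$, which are $I$-functions with the Gamma class removed. Known wall-crossing formulas turn $\Om^+$ into the Gromov--Witten theory of $Z$. When the $d_j$ are equal and divisible by the $w_i$, they turn $\Om^-$ into the FJRW theory of the hybrid model (Remark \ref{infty}).

For $\kappa=0$, the genus-$0$ correspondence is due to Chiodo--Ruan \cite{CR} for the quintic, and to Clader \cite{Cla} and Clader--Ross \cite{ClR} for hybrid models. In all genera it was recently established for the quintic \cite{CCF,Quintic}. Chang--Chao--Fan \cite{CCF} also state it for Calabi--Yau Fermat hypersurfaces. For $\kappa\ne0$, Acosta \cite{Aco} and Acosta--Shoemaker \cite{AS} related the $I$-functions by asymptotic expansion.

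\subsection{Relation to functors between categories}

\begin{thm}[Theorems \ref{MB} and \ref{square}]\label{A}
Let $\kappa\ge0$ and $l\in\Z$. There is a unique linear map $\U_l\colon H_+\to H_-$ such that every $\U_l\fH^+_\gamma$ has asymptotic expansion $\fH^-_\gamma$ as $\Re s\to+\infty$ in the strip \eqref{strip}. The diagram
\[
\xymatrix{\DMF(X_+,W)\ar[rr]^{\Orl_l}\ar[d]_{\ch}&&\DMF(X_-,W)\ar[d]^{\ch}\\H_+\ar[rr]^{\U_l}&&H_-}
\]
commutes. If $\kappa>0$, the Euler pairing of $\O_Z(j)$ with $\fH^+_\gamma$ is asymptotic to a power of $h_j$ times a single exponential $e^{\kappa h_j}$, up to a constant, with $h_j$ as in \eqref{hj}.
\end{thm}

Let $\Theta$ be the map $\U_l$ written in the frames $L_\pm$ (Definition \ref{Theta}). Our main result says that it relates the two theories in every genus.

\begin{thm}[Theorem \ref{main}]\label{B}
Let $\kappa\ge0$. Then $\Theta$ extends to an isometry $\widetilde\Theta\colon H_+[[z]]\to(H_-\oplus\C^\kappa)[[z]]$, whose additional rows correspond to the exponentials $e^{\kappa h_j}$, such that for all $g$ and all $n\ge1$
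\[
\Om^+=\widetilde\Theta^*\big(\Om^-\oplus\Om^{(1)}\oplus\dots\oplus\Om^{(\kappa)}\big).
\]
Here $\widetilde\Theta^*$ is Givental's graph sum and each $\Om^{(j)}$ is a cohomological field theory of rank one. If $\kappa=0$, then $\Om^\pm$ converge, and $\Om^-$ is to be continued along the strip.
\end{thm}

Thus the Landau--Ginzburg theory is a direct summand of the theory of a Fano complete intersection. The theory of a complete intersection of general type is a direct summand of the Landau--Ginzburg theory. As in \cite{FJR,Zhao}, insertions are of compact type. We do not insert primitive or other broad classes, and we do not compute the $\Om^{(j)}$.

For $\kappa=0$, Theorem \ref{A} contains Zhao's theorem (Remark \ref{zhao}), and in this case it is essentially known \cite{BH,CIJ,AL}. For $\kappa\neq0$, the closest results are in genus $0$: Sanda--Shamoto \cite{SS} treat Fano complete intersections in $\P^n$, and Shen--Zhang \cite{SZ} treat certain hypersurface singularities of general type. See also \cite{Ir1} for toric birational maps and \cite{CLR} for the physics.

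The proof of Theorem \ref{B} uses a variant of the mixed-spin-P fields of \cite{CLLL}, and writes localization as a graph sum as in \cite{Giv,CGL}. The exchange of two phases through the two roots of a quadratic equation, followed by the extraction of a leading term, is the mechanism of \cite{CCF}. Our use of stationary phase follows \cite{Ir2} and also occurs in \cite{CCF}. Three further ingredients are needed here:
\begin{itemize}
\item a master space which is Fano for every $\kappa$;
\item a Galois argument which splits off the rank-one theories;
\item an estimate for broad nodes, which replaces the vanishing theorems used for the quintic.
\end{itemize}

\subsection{Organization of the paper}
The two theories are defined in \S\ref{sec:th}. The maps $\U_l$ are found in \S\ref{sec:an} and matched with Orlov's functors in \S\ref{sec:orl}. We study the master space in \S\ref{sec:M} and prove Theorem \ref{B} in \S\ref{sec:main}.

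\section{Terminology}
Cohomology and Chow groups have complex coefficients, and degrees are complex degrees. We write $[\,\cdot\,]_+$ and $[\,\cdot\,]_-$ for the parts of a series with non-negative and negative powers of $z$. A series is \emph{regular} if its negative part vanishes. Put $R^\dagger(z)=R(-z)^*$, the adjoint. An \emph{isometry} is an isomorphism $R\colon H'[[z]]\to H[[z]]$ with $R^\dagger R=1$.

A \emph{system} on a space $H$ with pairing $\eta$ is a collection of $S_n$-equivariant maps $\Om_{g,n}\colon H^{\otimes n}\to H^*(\overline{\mathcal M}_{g,n})$ for $n\ge1$ and $2g-2+n>0$. It is a \emph{CohFT} if it satisfies the two gluing axioms. No unit is required.

For an isometry $R$, the system $R^*\Om$ on $H'$ is the usual sum over stable graphs. It has $\Om$ at the vertices, $R(z)$ on the legs and
\[
E_R=\frac{(R(z)\otimes R(z'))\,\eta'^{-1}-\eta^{-1}}{z+z'}
\]
on the edges, where $z,z'$ are set to $-\bar\psi$ and $\bar\psi$ is the cotangent class on $\overline{\mathcal M}_{g,n}$. This operation preserves CohFTs. It satisfies $(R_1R_2)^*=R_2^*R_1^*$, and the proof of this uses no gluing axiom \cite[\S2]{PPZ}, \cite[\S4.3]{CCF}. Block diagonal isometries preserve direct sums. We write $R_*=(R^{-1})^*$.

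\section{The two theories}\label{sec:th}
\subsection{Input data}
Let $G=\C^*$ act on $V=\operatorname{Spec}\C[x_1,\dots,x_N,p_1,\dots,p_r]$ with weights
\[
(D_1,\dots,D_{N+r})=(w_1,\dots,w_N,-d_1,\dots,-d_r).
\]
Here $N>r\ge1$, all $w_i,d_j$ are positive, and $\gcd(w_i)=1$. We assume that the $dW_j$ are independent at every nonzero common zero of the $W_j$. Then $X_+=[\{x\ne0\}/G]$ and $X_-=[\{p\neq0\}/G]$. Both are proper over $X_0=\operatorname{Spec}\C[V]^G$. The fibre over the origin is the zero section. We call it the \emph{core}; it contains the critical locus of $W$. Put
\[
S_+=\sum w_i,\qquad S_-=\sum d_j,\qquad\kappa=S_+-S_-,\qquad c=\prod(-d_j)^{d_j}\Big/\prod w_i^{w_i}.
\]
Fix an integer $k>|\kappa|$ divisible by all $w_i$ and $d_j$, and put $t=e^{s/k}$.

\begin{rmk}\label{sym}
From now on $\kappa\ge0$. Inverting $G$ exchanges $X_+$ with $X_-$ and changes the signs of $\kappa$ and $s$. The form of $W$ and of the R-charge matters only in Lemmas \ref{null}, \ref{chnar} and \ref{poly}, whose proofs do not use the sign of $\kappa$. So all results apply to $\kappa\le0$ as well.
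\end{rmk}

\subsection{State spaces}
Sectors are indexed by $\nu\in\frac1k\Z/\Z$. Let $N_\nu$ and $r_\nu$ count the $w_i$ and the $d_j$ whose product with $\nu$ is an integer. With $h=c_1(\O(1))$, the sector $\nu$ has cohomology $\C[h]/h^{N_\nu}$ for $X_+$ and $\C[h]/h^{r_\nu}$ for $X_-$.

The state space $H_\pm\subset H^*(IX_\pm)$ consists of the classes of cycles on the core. It is the ideal generated by the $h^{r_\nu}\one_\nu$ for $X_+$, and by the $h^{N_\nu}\one_\nu$ for $X_-$. Hence $\dim H_+-\dim H_-=\kappa$. The pairing of $\alpha$ with $\alpha'$ is the integral of $\operatorname{inv}^*\alpha'$ over such a cycle representing $\alpha$. It is nondegenerate. We set
\[
\deg(h^j\one_\nu)=j+\sum\langle D_i\nu\rangle-r,\qquad\deg z=1,\qquad\deg t=\kappa/k,
\]
where $\langle\cdot\rangle$ is the fractional part. Cycles are graded in the same way by codimension. The diagonal then has degree $\hat c=N-r-1$.

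The sector $Z_\nu$ of $Z$ is a complete intersection of dimension $N_\nu-r_\nu-1$, empty if $N_\nu\le r_\nu$. So $H_+$ is the image of the pushforward $H^*(IZ)\to H^*(I\P(w))$, and it is isomorphic to the ambient cohomology of $Z$.

\subsection{Moduli spaces and virtual classes}
Let $X$ be $X_+$, $X_-$ or the master space of \S\ref{sec:M}. The stack $Q=Q_{g,n}(X)$ of $0+$-stable LG-quasimaps parametrizes a twisted curve, a representable principal bundle for the gauge group, and a section of the associated bundle $\cV$. For $X_\pm$,
\[
\cV=\bigoplus\cL^{w_i}\oplus\bigoplus\cL^{-d_j}\otimes\omega_{\log}.
\]
The section is semistable away from finitely many non-special points. Each rational component has at least two special points, and has positive degree for the stability character if it has exactly two. In each degree $Q$ is a separated Deligne--Mumford stack of finite type, and the substack of sections of the critical locus of $W$ is proper \cite[Theorems 5.3.1 and 5.4.1]{FJR}. No good lift is needed for this stability.

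We add sections of the marked gerbes and weight virtual classes by their orders, as in \cite{Ts}. Cotangent classes $\psi_i$ are taken on the coarse curve. Residues give $\ev\colon Q\to Y=(IX)^n$. Let $\bW$ be the sum of the potentials on $Y$, and let $\Sigma$ be the divisor of markings. The stack of curves with a bundle and values at $\Sigma$ is smooth over $Y$. Relative to it, $Q$ has the obstruction theory given by $R\pi_*\cV(-\Sigma)$, and $dW$ gives a cosection
\[
\sigma\colon R^1\pi_*\cV(-\Sigma)\to R^1\pi_*\omega=\O.
\]
Its zero locus $Q(\sigma)$ is the proper substack above. To handle broad nodes we insert arbitrary cycles on $\bW^{-1}(0)$; compare \cite{CZ}.

\begin{lem}\label{null}
\begin{enumerate}
\item The cosection localized virtual pullback of \cite{KL,CKL} defines a map $\ev^!\colon A_*(\bW^{-1}(0))\to A_*(Q(\sigma))$.
\item It vanishes on the image of the Gysin map $\bW^!\colon A_*(Y)\to A_{*-1}(\bW^{-1}(0))$.
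\item If a cycle $\alpha$ on the core of $IX_\pm$ has class zero in $H_\pm$, then $\ev^!(\alpha\times T)=0$ for every cycle $T$ in the zero locus of the potential of the other factors.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Locally choose a sufficiently ample divisor $A$ on the curve, away from the special points. Near $A$, split each section $\mathbf x\in H^0(\cV(A))$ into a regular part $\mathbf x_+$ and a polar part $\mathbf x_-$. Then $Q$ is cut out by $\mathbf x_-=0$. The cosection extends to
\[
\tilde\sigma(e)=\operatorname{Res}_A\int_0^1dW_{\mathbf x_++u\mathbf x_-}(e)\,du,
\]
and the residue theorem gives $\tilde\sigma(\mathbf x_-)=\operatorname{Res}_AW(\mathbf x)=-\bW$. Let $T\to Y$ be integral. The normal cone $C_T$ of $Q\times_YT$ is the limit of the graphs of $\mathbf x_-/\tau$ as $\tau\to0$. So $-\bW/\tau$ is regular on the deformation space and restricts to $\sigma$ on $C_T$. If $\bW|_T=0$, then $C_T\subset\{\sigma=0\}$, as the construction requires.

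(2) Let $T_0$ be the divisor of $\bW|_T\ne0$. The divisor of $\bW/\tau$ and the deformation space of $T_0$ agree for $\tau\neq0$. Intersecting with $\tau=0$ gives $[C_{T_0}]=\sigma^![C_T]$ on $\{\sigma=0\}$. Components of $C_T$ on which $\sigma=0$ contribute nothing. For any other component $C$, blow up $Q(\sigma)$, so that $\sigma$ factors as $E\twoheadrightarrow\O(-B)\subset\O$ with kernel $K$. Then $\sigma^![C]=K\cdot C+B\cdot C$. By definition, the localized Gysin map sends these two terms to $-B\cdot0_E^![C]$ and $B\cdot0^!_E[C]$.

(3) Work $G$-equivariantly on the subspace of $V$ fixed by $e^{2\pi i\nu}$. For each $j$ with $d_j\nu\in\Z$, intersect with one of the pseudo-divisors $p_j=0$ and $W_j=0$. If two such classes differ in one choice, their sum lies in the image of $W^!$. Modulo this image, $[p=0]$ is therefore $\pm\Lambda$, where $\Lambda$ is cut out by all the $W_j$.

If $N_\nu>r_\nu$, cutting with a homogeneous system of parameters shows that $h^{N_\nu-r_\nu}\Lambda$ is a nonzero multiple of $[x=0]$. If $N_\nu\le r_\nu$, then $\Lambda$ is supported on $x=0$ and is a nonzero multiple of $h^{r_\nu-N_\nu}[x=0]$. On $X_\pm$ one of the loci $x=0$, $p=0$ is empty and the other is the core. So these relations put every $\alpha$ of class zero in the image of $W^!$. Now apply (2).
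\end{proof}

The map $\ev^!$ commutes with proper pushforward and flat pullback. It is multiplicative on products of cycles, by the product formula for localized Gysin maps \cite[\S4]{CLL}.

\begin{dfn}
Represent $\alpha_i\in H_\pm$ by cycles on the core, and put
\[
\Om^\pm_{g,n}(\alpha_1,\dots,\alpha_n)=\sum_{\ell\in\frac1k\Z}e^{s\ell}\operatorname{st}_*\ev^!(\alpha_1\times\dots\times\alpha_n)\big|_{\deg\cL=\ell},
\]
where $\operatorname{st}$ is the map to $\overline{\mathcal M}_{g,n}$.
\end{dfn}
By Lemma \ref{null}(3) the choice of cycles is irrelevant. The term $e^{s\ell}$ has cohomological degree $\hat c(g-1)+\sum\deg\alpha_i-\kappa\ell$. So $\Om^\pm_{g,n}$ is a Laurent polynomial in $t$ if $\kappa\neq0$.

\begin{rmk}\label{infty}
Up to sign, $\Om^+$ is the quasimap theory of $Z$ \cite{CJW}. By \cite{Zhou}, this is the Gromov--Witten theory of $Z$ translated by the polynomial part of the $I$-function. If the $d_j$ are equal and divisible by the $w_i$, then $\Om^-$ is obtained in the same way from FJRW theory \cite{CJR}. We do not use these facts in the proofs.
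\end{rmk}

\subsection{Givental's formalism}
A \emph{chain} is a quasimap with $(g,n)=(0,2)$. On it $\omega_{\log}$ is trivial. So chains are ordinary quasimaps, and their moduli stack is proper over $X_0$ \cite{CCK}. At a node the two residues are opposite, so gluing uses the map $\iota$ which inverts the sector and sends $p$ to $-p$.

Suppose that stacks of chains are glued to $Q$ along its markings. The normalization sequence makes the obstruction theories compatible. By \cite[\S2.2]{CKL}, the localized virtual class of the glued stack pushes forward to $\ev^!$ of the cycle on $\bW^{-1}(0)$ pushed forward from the chains. We call this \emph{cutting}.

Let $\langle\ ,\ \rangle$ be the generating function of chains. Define $L(z)$ by
\[
(L\alpha,\alpha')=(\alpha,\alpha')+\Big\langle\frac{\alpha}{-z-\psi_1},\alpha'\Big\rangle.
\]
The class $\psi_1+\psi_2$ is the divisor of reducible chains. This gives the standard identities $L^\dagger L=1$ and
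\begin{gather}
\mathsf V(z,z'):=\Big\langle\frac{\cdot}{z-\psi_1},\frac{\cdot}{z'-\psi_2}\Big\rangle=\frac{(L(z)^{-1}\otimes L(z')^{-1})\eta^{-1}-\eta^{-1}}{z+z'},\label{V}\\
f(z)+\Big\langle f(-\psi_1),\frac{\cdot}{z-\psi_2}\Big\rangle=L^{-1}[Lf]_+\quad\text{for regular }f.\label{P}
\end{gather}
Likewise $\psi_i-\bar\psi_i$ is the divisor where the $i$-th marking lies on a chain. So inserting $f(-\psi_i)$ is the same as inserting $[Lf]_+(-\bar\psi_i)$. For $X_\pm$ we put $L_\pm=L\,e^{-sh/z}$.

For $a\in\mathbb Q$ put
\[
(u)_a=\prod_{b\le0}(u+bz)\Big/\prod_{b\le a}(u+bz),\qquad b\in a+\Z.
\]
For $\gamma\in\mathbb R\setminus\frac1k\Z$ put $m_i=\lceil D_i\gamma\rceil$ and
\[
I_\gamma=\sum_{\ell\in\frac1k\Z}e^{s(\ell+h/z)}\prod_i(D_ih)_{D_i\ell-m_i}\,\one_{-\ell}.
\]
This is a formal series whose coefficients are rational functions of $h$ and $z$. Let $\cF$ be the module generated by all $I_\gamma$ under $z$, $t^{\pm1}$ and $\theta=z\partial_s$. For $f\in\cF$, let $f^\pm$ be its image with values in $H^*(IX_\pm)$. Only $\ell>\gamma$ contributes to $I^+_\gamma$, and only $\ell<\gamma$ to $I^-_\gamma$. The usual $I$-functions correspond to small negative $\gamma$.

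\begin{lem}\label{graph}
Let $X$ be $X_\pm$ or the master space, and let $D_i$ denote both the weights and the divisor classes of its coordinates. Let $m_i$ be integers with $m_i>D_i\cdot\gamma$ for some real cocharacter $\gamma$. Then for $j\ge0$ each Novikov coefficient of
\[
L(z)\sum_\beta\mathbf q^\beta(h+z\deg_\beta\cL)^j\prod_i(D_i)_{D_i\cdot\beta-m_i}\one_{-\beta}
\]
is the class of an equivariant cycle on the core, polynomial in $z$. In particular $L_\pm f^\pm$ is regular and $H_\pm$-valued for all $f\in\cF$.
\end{lem}
\begin{proof}
This is the graph space argument of \cite{CCK} with a twist. Take a parametrized $\P^1$ with a possibly empty chain attached at $\infty$ and one marking at the far end. Consider quasimaps from such curves whose $i$-th field is twisted by $\O(-m_i[0])$.

Add a coordinate $x_0$, and add a factor $\C^*$ to the gauge group acting with weights $-m_i$ on the old coordinates and $1$ on $x_0$. If the new entry of the stability character is large, the inequalities $m_i>D_i\cdot\gamma$ make $x_0=0$ unstable, and the quotient is again $X$. Our stack is closed in the graph space of this presentation: the new line bundle has degree one, $x_0$ vanishes at $0$, and the marking lies over $\infty$. So it is proper over $X_0$. By the same inequalities, every nonconstant invariant monomial vanishes at $0$, hence identically. Thus the stack is proper and evaluates to the core.

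Push its virtual class forward, equivariantly for the rotation of $\P^1$, after capping with $c_1(\cL|_0)^j$. On the fixed loci the $\P^1$ carries only a base point at $0$, of some degree $\beta$. The cohomology of the $i$-th field contributes $(D_i)_{D_i\cdot\beta-m_i}$. The node at $\infty$, if present, contributes $1/(-z-\psi_1)$. Localization gives the stated expression.
\end{proof}

Fix $0<\epsilon<1/k$ and a representative of each $\nu$. Put $f_{\nu,j}=\theta^j(e^{s\nu}I_{-\nu\mp\epsilon})$, with the upper sign if $N_\nu\ge r_\nu$. The $t^0$-term of $e^{-sh/z}f_{\nu,j}$ is a nonzero multiple of $h^{j+\min(N_\nu,r_\nu)}\one_\nu$. Let
\[
\cB_\pm=\{f_{\nu,j}:0\le j<\pm(N_\nu-r_\nu)\},\qquad\cB=\{f_{\nu,j}:0\le j\le|N_\nu-r_\nu|\}.
\]
For $f\in\cB_\pm$ the $L_\pm f^\pm$ are homogeneous power series in $t^{\pm1}$, and their constant terms form a basis of $H_\pm$. Homogeneity has the following consequences.
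\begin{itemize}
\item If $\kappa>0$, every $L_+f^+$ lies in $H_+[t^{\pm1},z]$, and $\cB_+$ gives a basis of this module. The $z$-coefficients of $L_-e^{sh/z}$ and of $L_-f^-$ are Laurent polynomials in $t$.
\item If $\kappa=0$, then $(f^\pm)_{f\in\cB_\pm}=L_\pm^{-1}\cdot(L_\pm f^\pm)_{f\in\cB_\pm}$ is a block Gauss decomposition. So the entries of $L_\pm$ are rational functions of those of the $f^\pm$.
\end{itemize}

\section{Analytic continuation and asymptotic expansion}\label{sec:an}
\subsection{The $\fH$-functions}
Put $g(\xi)=\prod_i\Gamma(1-m_i+D_i\xi)^{-1}$ and
\[
\fH^\pm_\gamma(s)=\sum_\ell e^{s\xi}g(\xi)\big|_{\xi=\ell+h/2\pi i}\,\one_{-\ell}\in H_\pm.
\]
Let $\Gamma_\pm=\sum_\nu\prod_i\Gamma(1-\langle D_i\nu\rangle+D_ih)\one_\nu$ be the Gamma class, and let $\deg_0$ be the degree in $h$. Since $(u)_a=z^{-\lceil a\rceil}\Gamma(1-\langle-a\rangle+u/z)/\Gamma(1+a+u/z)$, we have
\[
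I^\pm_\gamma=z^{\sum m_i-r}\,\Psi_\pm\fH^\pm_\gamma(s-\kappa\log z),\qquad\Psi_\pm=z^{-\deg}z^{\kappa h}\,\Gamma_\pm\,(2\pi i)^{\deg_0}.
\]
If $\kappa>0$, then $\fH^+_\gamma$ is entire and $\fH_\gamma^-$ is a formal series. If $\kappa=0$, they converge on the two sides of $|ce^s|=1$. They then solve a hypergeometric equation which is singular only at $ce^s=1$.

\subsection{The linear maps}
Let $P_+=\prod(y^{w_i}-1)$ and $P_-=\prod(y^{d_j}-1)$. The substitution $y\mapsto\sum_\nu e^{h-2\pi i\nu}\one_\nu$ identifies $\C[y^{\pm1}]/(P_\pm)$ with $H^*(IX_\pm)$. In both cases $H_\pm$ is the image of the ideal $(P_+,P_-)$.

\begin{dfn}
The map $\U_l\colon H_+\to H_-$ writes a class as a combination of $y^l,\dots,y^{l+S_+-1}$ and reduces it modulo $P_-$. The functional $\chi_j$ on $H_+$ is induced by $y^a\mapsto\chi(\P(w),\O(a-j))$.
\end{dfn}

\begin{thm}\label{MB}
\begin{enumerate}
\item The function $\U_l\fH^+_\gamma$ extends analytically to the strip
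\begin{equation}\label{strip}
|\Im s-\pi(S_++2l-1)|<\pi(1+\kappa/2).
\end{equation}
It has asymptotic expansion $\fH^-_\gamma$ as $\Re s\to+\infty$ in closed substrips. If $\kappa=0$, it equals $\fH^-_\gamma$ for $|ce^s|>1$. No other linear map $H_+\to H_-$ gives this expansion for all $\gamma$.
\item Let $\kappa>0$ and
\begin{equation}\label{hj}
h_j=-|c|^{1/\kappa}\exp\big((s+\pi iS_+-2\pi ij)/\kappa\big),\qquad\text{so that }h_j^\kappa=ce^s.
\end{equation}
Then $\chi_j(\fH^+_\gamma)\sim Ch_j^{\mu}e^{\kappa h_j}$ as $\Re s\to+\infty$ with $|\Im s+\pi S_+-2\pi j|<\pi\kappa/2$, for constants $C\neq0$ and $\mu$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Put $v=e^{2\pi i\xi}$. Consider the integral, with values in $\C[y^{\pm1}]/(P_-)$,
\[
J(s)=-\int_{\gamma-i\infty}^{\gamma+i\infty}e^{s\xi}g(\xi)\Big(\frac yv\Big)^l\frac{P_+(y)}{P_+(v)(y-v)}\,v\,d\xi.
\]
On vertical strips, $|g|$ is at most a polynomial times $e^{\pi(S_++S_-)|\Im\xi|/2}$. The rational factor is $O(|v|^{1-l})$ at $0$ and $O(|v|^{-l-S_+})$ at $\infty$. So $J$ converges in \eqref{strip}. Write
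\[
\frac{P_+(y)}{P_+(v)(y-v)}=\frac{P_+(y)-P_+(v)}{(y-v)P_+(v)}+\frac1{y-v}.
\]
The two terms have denominators $P_+(v)$ and $P_-(v)$. The zeros of $g$ cancel those of $P_+(v)$ to the left of the contour, and those of $P_-(v)$ to the right.

Move the contour to the right in integer steps. For $\Re\xi\ge1$, Stirling's formula gives the bound above with an extra factor $(|c|e^\kappa|\xi|^{-\kappa})^{\Re\xi}$. So the remainder tends to zero if $\kappa>0$, or if $\kappa=0$ and $|ce^s|<1$. Only the first term has residues. By Hermite's interpolation formula they sum to $\U_l\fH^+_\gamma$.

Now move the contour to $\Re\xi=\gamma-m$. Only the second term has residues, and they are the terms of $\fH^-_\gamma$ with $\ell>\gamma-m$. The remainder is $O(e^{(\gamma-m)\Re s})$. If $\kappa=0$ and $|ce^s|>1$, it tends to zero as $m\to\infty$.

For uniqueness, take a linear functional whose value on each $\fH^+_\gamma$ has zero expansion. This value solves a hypergeometric equation in $e^s$. At infinity the equation is regular singular if $\kappa=0$, and has the single level $1/\kappa$ otherwise. The strip is wider than $\pi\kappa$, so the value vanishes by Watson's lemma \cite{LR}. The values of the $\fH^+_\gamma$ span $H_+$, because $\cB_+$ gives a basis. So the functional is zero.

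(2) The number $\chi_j(p(y))$ is the sum of the residues of $p(v)v^{-j}\prod(1-v^{-w_i})^{-1}dv/v$ at the roots of unity. Move the contour as above and use the reflection formula. This shows that $\chi_j(\fH^+_\gamma)$ is a nonzero multiple of
\[
\int_{\gamma-i\infty}^{\gamma+i\infty}e^{(s+\pi iS_+-2\pi ij)\xi}\,\frac{\prod_{i\le N}\Gamma(m_i-w_i\xi)}{\prod_{a\le r}\Gamma(1-m_{N+a}-d_a\xi)}\,d\xi.
\]
By Gauss's multiplication formula, this is a constant times a Meijer function $G^{S_+,0}_{S_-,S_+}$ of argument $(-h_j)^\kappa$. The claim is Barnes's asymptotic formula for that function \cite[\S5.7]{Luke}.
\end{proof}

\begin{dfn}\label{Theta}
Put $\Theta=L_-\Psi_-\U_l\Psi_+^{-1}L_+^{-1}$. If $\kappa=0$, we continue $L_-$ along \eqref{strip}. If $\kappa>0$, we take the asymptotic expansion as $\Re s\to+\infty$ with $s-\kappa\log z$ in \eqref{strip}.
\end{dfn}
Asymptotic expansions in strips can be differentiated, so Theorem \ref{MB} gives
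\begin{equation}\label{Th}
\Theta L_+f^+=L_-f^-\qquad\text{for all }f\in\cF.
\end{equation}
For $\kappa>0$, taking $f\in\cB_+$ shows that $\Theta$ exists. It is a power series in $z$ over $\C[t^{\pm1}]$, and the maps $\U_l$ give its analytic lifts in the various strips.

\section{Orlov functors}\label{sec:orl}
Let $\mathcal G_l^\pm$ be the category of graded matrix factorizations of $W$ on $[V/G]$ whose underlying bundle is a sum of shifts of $\O(a)$ with $l\le a<l+S_\pm$. Restriction $\mathcal G^\pm_l\to\DMF(X_\pm,W)$ is an equivalence \cite{Seg,BFK}. Define
\[
\Orl_l\colon\DMF(X_+,W)\xleftarrow{\ \sim\ }\mathcal G_l^+\longrightarrow\DMF(X_-,W).
\]
This is the projection in Orlov's semiorthogonal decomposition \cite{Orl,BFK}. It kills the $\kappa$ twists of the Koszul factorization of $\{p=0\}$ which lie in $\mathcal G^+_l$. Pushing forward along $i\colon Z\to\P(w)$ and pulling back to $X_+$ gives an equivalence $\Db(Z)\cong\DMF(X_+,W)$ \cite{Shi,Hir}. It identifies these $\kappa$ objects with shifts of consecutive line bundles.

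The restriction of a factorization $E$ to the core is a bounded complex. Its class $[E^{\rm even}]-[E^{\rm odd}]$ lies in $\Z[y^{\pm1}]/(P_\pm)$, where $y=[\O(1)]$. Let $\ch(E)\in H^*(IX_\pm)$ be its image. This is the orbifold Chern character followed by $\operatorname{inv}^*$, as in \cite{CIR}. For $\mathcal E\in\Db(Z)$ it is the character of $i_*\mathcal E$, so $\chi_j(\ch\mathcal E)=\chi(\O_Z(j),\mathcal E)$.

\begin{lem}\label{chnar}
The classes $\ch(E)$, for $E\in\DMF(X_\pm,W)$, lie in $H_\pm$ and span it.
\end{lem}
\begin{proof}
On $X_+$, Riemann--Roch puts the character of $i_*\mathcal E$ in the image of $H^*(IZ)$, which is $H_+$. So the class of any factorization on $[V/G]$ lies in the ideal $(P_+,P_-)$. Every object on $X_-$ is the restriction of such a factorization. The twists of the core have classes $\pm y^aP_\mp$, which span.
\end{proof}

\begin{thm}\label{square}
For every $E\in\DMF(X_+,W)$ we have $\ch(\Orl_lE)=\U_l\ch(E)$.
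\end{thm}
\begin{proof}
The class of the lift of $E$ to $\mathcal G^+_l$ is a combination of $y^l,\dots,y^{l+S_+-1}$. It reduces to $\ch(E)$ modulo $P_+$ and to $\ch(\Orl_lE)$ modulo $P_-$.
\end{proof}

\begin{rmk}\label{zhao}
For two cubics in $\P^5$, the strip \eqref{strip} is the window $w_{l+3}$ of \cite{Zhao}. Up to a constant, $\fH^+_{-\epsilon}$ is $e^{3h}(1-e^{-3h})^2$ times Zhao's $\fH_{\rm GW}$, while $i_*$ multiplies characters by $(1-e^{-3h})^2$. This accounts for the shift by $3$ and the twist by $\O(-3)$ in Zhao's theorem, whose arrows are inverse to ours.
\end{rmk}

\section{The master space}\label{sec:M}
\subsection{Definition and polynomiality}
Add two coordinates $u_1,u_2$ and a second factor $\C^*$ to the gauge group. Give $x_i,p_j,u_1,u_2$ the weights $(w_i,0)$, $(-d_j,0)$, $(k,1)$, $(0,1)$. Let $M$ be the quotient for the character $(k,2)$. Its semistable locus is
\[
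(x,u_1)\ne0,\qquad(p,u_2)\ne0,\qquad(u_1,u_2)\ne0.
\]
Its affine quotient is $X_0$. Its core $\{x=0\}\cup\{p=0\}$ is proper and contains the critical locus of $W$.

Let $\C^*$ scale $u_1$, with equivariant parameter $\la$. The classes $a_i$ of the divisors $u_i=0$ satisfy $a_1-a_2=kh+\la$. The fixed locus $F$ has three components:
\[
X_+=\{u_1=0\},\qquad X_-=\{u_2=0\},\qquad B\mu_k=\{x=p=0\}.
\]
The normal bundle of $X_\pm$ has Euler class $\pm(\la+kh)$. Over $\C(\la)$, restriction to $F$ identifies the state space with $H_M=H_+\oplus H_-\oplus H_0$, where $H_0=H^*(IB\mu_k)$.

Let $\beta_i$ be the degree of the line bundle of $u_i$. It is an integer by the choice of $k$, and $\deg\cL=(\beta_1-\beta_2)/k$. We use the Novikov weight $(\la q_1)^{\beta_1}(\la q_2)^{\beta_2}$, so that $\deg q_1=-\deg q_2=\kappa/k$ when $\deg\la=1$. This defines $L_M$ and a system $\Om^M$, where insertions are represented by fixed cycles on the core of $IF$.

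For $f=e^{sh/z}\sum f_jt^j\in\cF$ put
\[
f^M=\sum_{\beta_1,\beta_2\in\Z}(\la q_1)^{\beta_1}(\la q_2)^{\beta_2}(a_1)_{\beta_1}(a_2)_{\beta_2}f_{\beta_1-\beta_2},\qquad e_f=L_Mf^M.
\]
In each degree, rational functions of $z$ are expanded at $z=0$. Let $\F=\C(q_1,q_2,\la)$.

\begin{lem}\label{poly}
Each $\Om^M_{g,n}$ and each $e_f$ is a Laurent polynomial in $q_1,q_2$. The $e_f$ are regular, and those with $f\in\cB$ form a basis of $H_M\otimes\F[[z]]$.
\end{lem}
\begin{proof}
On each component of a quasimap, one of the pairs $\{u_1,u_2\}$, $\{x_i,u_2\}$, $\{p_j,u_1\}$ is generically nonzero. Hence $\beta_1\ge0$ and $\beta_2\ge-k(2g-2+n)$. The virtual dimension is a constant plus
\[
(1+\kappa/k)\beta_1+(1-\kappa/k)\beta_2.
\]
Both coefficients are positive. An equivariant cycle vanishes if its dimension exceeds that of the space. So only finitely many degrees contribute to $\Om^M_{g,n}$.

For $f=\theta^jt^{-i}I_\gamma$, apply Lemma \ref{graph} with twists $i$ and $0$ for $u_1$ and $u_2$, and with a cocharacter $(\gamma,\gamma')$, $\gamma'\ll0$. This gives regularity, and the same count gives finiteness. For $f\in\cB$, the three pairs above show that $f^M$ is a power series in $q_1,q_2$. Its constant term is a nonzero multiple of $h^{j+\min(N_\nu,r_\nu)}\one_\nu$. Since $h=-\la/k$ on $B\mu_k$, these classes form a basis of $H_M$.
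\end{proof}

\subsection{Localization}
Put $\varphi(t)=\la(q_1/t+q_2t+\log t)$. Its critical points are the roots $t_+=q_1+\cdots$ and $t_-=-q_2^{-1}+\cdots$ of
\[
q_2t^2+t-q_1=0.
\]
Its Hessians in $\log t$ are $\delta_\pm=\pm\la(1+4q_1q_2)^{1/2}$. Note that $\F(t_+)=\C(t_+,t_-,\la)$. We fix square roots of $\pm\la$, and hence of $\delta_\pm$.

A Laurent series in $q_1,q_2$, or in a root of $q_1$ and $q_2$, \emph{has a limit} if its coefficients lie in $\C[\la^{-1}]$. Its limit is its value at $\la^{-1}=0$. We regard $\overline\F$ and all these series as lying in one algebraic closure of the fraction field of $\overline{\C(\la)}[[q_1,q_2]]$.

Let $L_F$ be defined by the fixed chains which map generically to $F$ on every component. Let $R=(R_+,R_-,R_0)$ be $L_FL_M^{-1}$, followed by multiplication by $(\pm(\la+kh))^{-1/2}$ on $H_\pm$. This rescaling restores the original pairing of $H_\pm$.

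\begin{prop}\label{loc}
The map $R$ is an isometry, and $R_*\Om^M=\Om'\oplus\Om^0$. Here $\Om^0$ is a CohFT on $H_0$, and $\Om'$ is a system on $H_+\oplus H_-$ such that $\la^{1-g-n/2}\Om'_{g,n}$ has the limit
\[
\bigoplus_\pm(\delta_\pm/\la)^{g-1+n/2}\,\Om^\pm_{g,n}(t_\pm).
\]
\end{prop}
\begin{proof}
We perform the rescaling at the end.

\emph{Step 1: graphs.} Call a component of a fixed quasimap \emph{moving} if it does not map generically to $F$. It then has infinitely many automorphisms. So it is rational with two special points, has no base points, and has nonzero tangent weights at its ends.

A \emph{vertex} is a maximal connected union of non-moving components which contains a stable component. The rest of the curve consists of chains, which are the legs and edges of a stable graph. Apply localization \cite[\S3]{CKL}, replace $\psi$ by $\bar\psi$ at the vertices, and cut. We obtain a sum over stable graphs. Each vertex carries the theory of a component of $F$, twisted by the inverse Euler class of the moving part. Each leg carries a cycle on the core, because a chain has constant image in $X_0$. Each edge carries a cycle $\bar E(z,z')$ on $IF\times IF$.

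At $B\mu_k$ the moduli stacks are proper and there is no cosection. So the usual splitting of the virtual class makes this vertex a CohFT $\Om^0$.

\emph{Step 2: chains.} Let $\Lambda(z)\alpha$ be $\alpha|_F$ plus the contribution of the chains with $\alpha$ at the first marking and a moving last component. Let $E(z,z')$ be the contribution of the chains with moving components at both ends. In both cases a free end has the factor $1/(z-\psi)$, which smooths the node. These series are regular, since $\psi$ has nonzero weight there.

Localize the two-point functions of $M$ and remove the non-moving subchains at the free ends. By \eqref{P},
\[
L_M^{-1}=L_F^{-1}[L_F\Lambda]_+,\qquad\mathsf V_M-\mathsf V_F=(L_F^{-1}\otimes L_F^{-1})[(L_F\otimes L_F)E]_+.
\]
So $R=[L_F\Lambda]_+=1+O(q)$ is an isometry, and the legs carry $R$. By \eqref{V}, the correspondence $\bar E$ acts on the state space as the bivector $[(L_F\otimes L_F)E]_+=E_R$.

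\emph{Step 3: vertices.} A vertex at $X_+$ is a quasimap to $X_+$ of degree $\ell$ together with the divisor $D$ of $u_2$, of degree $\beta$. The moving part is $R\pi_*\cL^k(D)$ with weight $\la$. Its rank is $k\ell+\beta+1-g$. So the part of degree $j$ of its inverse Euler class appears with the factor
\[
\la^{g-1+\beta-j}q_1^{k\ell}(q_1q_2)^\beta.
\]
Order the points of $D$. The map to $Q_{g,n}(X_+)$ which forgets them is a tower of $\beta$ universal curves, and the virtual class is the flat pullback. So the terms with $j<\beta$ push forward to zero. The term $j=\beta$ gives the virtual class times a fibre integral.

The Chern roots of $\pi_*(\cL^k(D)|_D)$ are $c_1(\cL^k\otimes\omega_{\log}^{-1})_b+\sum_{a<b}\Delta_{ab}$, where $\Delta_{ab}$ are the diagonals. Moreover $\Delta_{ab}^2=-c_1(\omega_{\log})\Delta_{ab}$. So the fibre integral is a universal polynomial in $k\ell$ and $\deg\omega_{\log}$, and we may compute it on an unmarked smooth curve. By the formulas for symmetric products \cite[Chapter VIII, \S2]{ACGH}, the integral of the inverse Euler class of this bundle is the coefficient of $\xi^\beta$ in
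\[
\la^{k\ell+1-g}(\la+\xi)^{-k\ell-\beta-1}(\la+2\xi)^g.
\]
Multiply by $(\la^2q_1q_2)^\beta$ and sum by Lagrange inversion. The result is $(t_+/q_1)^{k\ell}(\delta_+/\la)^{(\deg\omega_{\log})/2}$. The same computation applies to $X_-$. Hence, for any inserted cycle, the vertex at $X_\pm$ is
\begin{equation}\label{vert}
(\pm\la)^{-n/2}\,\delta_\pm^{g-1+n/2}\big(\Om^\pm_{g,n}(t_\pm)+O(1/\la)\big).
\end{equation}
Lemma \ref{null}(3) holds for these vertices too, by flat pullback.

\emph{Step 4: broad nodes.} Suppose that a chain maps to a nonzero point of $X_0$. Then some $x_i$ and some $p_j$ vanish nowhere on it. So $\beta_1=\beta_2$, and its ends lie over one point of $X_+\cap X_-\subset[V/G]$ in opposite sectors. Thus, away from the product of the cores, $\bar E$ is supported on the graph of $\iota$, and only terms with $\beta_1=\beta_2$ occur there.

The series $\bar E$ is homogeneous of degree $\hat c$, while a cycle in the closure of that graph has degree at least $\hat c$. So the terms of $\bar E$ with a positive power of $\la$ are supported on the product of the cores. The same holds for the terms with an end in $B\mu_k$. The cores are weighted projective stacks, so these terms are sums of products of cycles. By Step 2 and Lemma \ref{null}(3), we may replace them by the corresponding terms of $E_R$.

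We may therefore write $\bar E=E_R+E'$, where $E'$ has both ends in $X_+\sqcup X_-$ and has no positive power of $\la$. Let $\Om'$ be the sum over graphs with vertices at $X_\pm$ and with $E'$ on every edge. Contracting the $E'$-edges in the graph sum gives $\Om^M=R^*(\Om'\oplus\Om^0)$. After rescaling, the factor $(\pm\la)^{-n/2}$ disappears from \eqref{vert} and $E'$ is $O(1/\la)$. The exponent $g-1+n/2$ is additive over vertices. So only the graphs without edges contribute to the limit of $\Om'$.
\end{proof}

\subsection{Computation of $R_\pm$}
Let $\cA_\pm$ be the formal stationary phase expansion of $\int e^{\varphi/z}f\,dt/t$ at $t_\pm$, normalized so that
\[
\cA_\pm f=f(t_\pm)+\sum_{j\ge1}(z/\la)^j(\mathcal D_jf)(t_\pm).
\]
The higher derivatives of $\varphi$ in $\log t$ at $t_\pm$ equal $\delta_\pm$ or $-\la$. So $\mathcal D_j$ is a polynomial in $\partial_s$ and $\la/\delta_\pm$, the same for both signs.

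\begin{lem}\label{sp}
There are operators $C_\pm=1+O(1/\la)$ on $H_\pm$, with poles of finite order in $z$ at each power of $1/\la$, such that
\[
R_\pm e_f=\delta_\pm^{-1/2}\,C_\pm\,L_\pm(t_\pm)\,\cA_\pm f^\pm\qquad\text{for all }f\in\cF.
\]
If $\kappa>0$, the $z$-coefficients of $C_-$ are polynomials in $t_-^{\pm1}$, $1/\la$ and $\la/\delta_-$. If $\kappa=0$, those of $C_\pm$ are polynomials in $1/\la$ and $\la/\delta_\pm$, whose coefficients are functions of $s_\pm=k\log t_\pm$ that continue meromorphically away from $ce^{s}=1$.
\end{lem}
\begin{proof}
Put $J(\mu)=e^{\varphi(t_+)/z}\delta_+^{-1/2}\cA_+(t^\mu)$. Differentiation under the integral gives $z\partial_{q_2}J(\mu)=\la J(\mu+1)$. At $q_2=0$, integration by parts gives $(\la+z\mu)J(\mu)=\la q_1J(\mu-1)$. Hence for $j\in\Z$
\[
J(j+kh/z)=\sum_{\beta\ge0}\frac{(\la q_2)^\beta}{z^\beta\beta!}(\la q_1)^{j+\beta}(\la+kh)_{j+\beta}\cdot J(kh/z)\big|_{q_2=0}.
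\]
On $X_+$ we have $a_1=\la+kh$ and $a_2=0$. Therefore
\[
f^M|_{X_+}=(\la/\delta_+)^{1/2}e^{\phi/z}q_1^{-kh/z}\Delta^{-1}\cA_+f^+.
\]
Here $\phi=\varphi(t_+)-\varphi(t_+)|_{q_2=0}$, and $\Delta=q_1^{-kh/z}\cA_+(t^{kh/z})|_{q_2=0}=1+O(1/\la)$ depends only on $h,z,\la$. So the formula holds with
\[
C_+=(1+kh/\la)^{-1/2}\,\mathcal N L_+\Delta^{-1}L_+^{-1},\qquad\mathcal N=L_Fe^{\phi/z}q_1^{-kh/z}L_+^{-1}=1+O(1/z).
\]

Define $K$ by $L_+\Delta^{-1}\cA_+f^+=(1+K)L_+f^+$ for $f\in\cB_+$. Then $K=O(1/\la)$. Also $K=O(q)$, by the formula for $f^M|_{X_+}$. Since $R_+e_f$ is regular, so is $\mathcal N(1+K)$. This means
\[
\mathcal N=1-[\mathcal NK]_-.
\]
Iterating gives $\mathcal N=1+O(1/\la)$. At each power of $1/\la$, the series $L_+\cA_+f^+$ is a finite combination of the $L_+(\theta^jf)^+$ with coefficients Laurent polynomial in $z$. Taking $f\in\cB_+$ bounds the poles of $C_+$. The proof for $X_-$ is the same.

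For $X_-$, and also for $X_+$ when $\kappa=0$, homogeneity shows that every term of $K$ strictly raises the sum of the degree in $H_\pm$ and the degree in $z$. So the iteration stops after finitely many steps, and each $z$-coefficient involves finitely many powers of $1/\la$. The remaining claims follow from the end of \S\ref{sec:th}.
\end{proof}

\subsection{The summands of rank one}
\begin{prop}\label{coul}
Over $\overline\F$ there is an orthogonal decomposition
\[
H_M[[z]]=\cH\oplus\Lambda_1\oplus\dots\oplus\Lambda_{k+\kappa},
\]
where the $\Lambda_j$ have rank one and are permuted by $\operatorname{Gal}(\overline\F/\F)$, with the following properties.
\begin{enumerate}
\item The map $R$ sends the sum of the last $k$ lines onto $H_0[[z]]$, and the first $\kappa$ lines into $H_+[[z]]$. The latter images have generators of norm one which have limits. The limit lines are invariant under $L_+\theta L_+^{-1}$, with eigenvalues $h_1,\dots,h_\kappa$ at $z=0$.
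\item Let $\tilde\rho$ be an isometry which trivializes each summand separately. Then $\tilde\rho_*\Om^M$ is the direct sum of a system for $\cH$ and a CohFT for each $\Lambda_j$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: relations.} Put $\nabla_i=L_M(zq_i\partial_{q_i}+a_i)L_M^{-1}$ and $\nabla=(\nabla_1-\nabla_2-\la)/k$. From the definition of $f^M$,
\[
\nabla_1e_f=\la q_1e_{f/t},\qquad\nabla_2e_f=\la q_2e_{tf},\qquad\nabla e_f=e_{\theta f}.
\]
So these connections are regular and defined over $\F$. They preserve the pairing, and $R$ makes them block diagonal. At $z=0$ they give commuting operators $t=\nabla_2/\la q_2$ and $\xi=\nabla$.

Raising $m_i$ by one applies $D_i\theta-m_iz$ to $I_\gamma$. So modulo $z$, any two $I_\gamma$ become proportional after applying suitable powers of $\theta$. Moreover $I_{\gamma+1}=t^kI_\gamma$. Hence the part of $H_M$ on which $\xi$ is invertible is a cyclic module over the coordinate ring of
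\begin{equation}\label{vac}
\xi^\kappa=ct^k,\qquad\la(q_1/t-q_2t-1)=k\xi.
\end{equation}

\emph{Step 2: solutions.} Eliminating $\xi$ from \eqref{vac} gives an equation of degree $k+\kappa$ in $t$, because $k>\kappa$. There are $k$ solutions with $\xi\equiv-\la/k$ modulo $q$. We call them \emph{outer}.

If $\kappa>0$, Hensel's lemma gives $\kappa$ further solutions, which we call \emph{inner}. They satisfy $t=t_++O(1/\la)$ and $\xi=h_j(t_+)+O(1/\la)$. They lie in the ring
\[
\mathcal R=\C[[q_1q_2]][q_1^{\pm1/m}][[1/\la]],
\]
where $m$ is sufficiently divisible. Since $\deg q_1>0$, homogeneous elements of $\mathcal R$ are Laurent series which have a limit. So \eqref{vac} has $k+\kappa$ simple solutions. Their values of $\xi$ are nonzero and distinct.

Take two irreducible components of the curve $\xi^\kappa=ct^k$ in $(\C^*)^2$, possibly equal. Choose a point on each, with different values of $t$. The parameters $(\la q_1,\la q_2,\la)$ for which both points solve \eqref{vac} form an affine line. So the incidence variety is irreducible. Hence $\operatorname{Gal}(\overline\F/\F)$ is transitive on ordered pairs of distinct solutions on these components. Every component contains an outer solution, and also an inner one if $\kappa>0$.

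\emph{Step 3: decomposition.} At $z=0$ and modulo $q$, the eigenvalues of $(\nabla_1,\nabla_2)$ are $(\la,0)$ on $H_+$, $(0,-\la)$ on $H_-$ and $(0,0)$ on $H_0$. So outer solutions can occur only in $H_0$, and inner ones only in $H_+$. By Step 1, each has multiplicity at most one. Since $\dim H_0=k$, all outer solutions occur. By Galois conjugation, so do all inner ones.

A connection $z\partial+A(z)$ splits uniquely along any splitting of $A(0)$ into blocks without common eigenvalues. Indeed, one solves for the projectors order by order, dividing only by differences of eigenvalues. Apply this to $\nabla$, and let $\cH$ be the block of the eigenvalue $0$. Uniqueness gives orthogonality, Galois equivariance and compatibility with $R$.

By Lemma \ref{sp}, if $\kappa>0$ the connection on the block $H_+$ is homogeneous over $\mathcal R$, with limit $L_+\theta L_+^{-1}$. The inner values of $\xi$ and their differences are units of $\mathcal R$. So the inner lines are defined over $\mathcal R$ and have homogeneous generators. After increasing $m$ we can normalize these. This proves (1).

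\emph{Step 4: splitting.} Call a set $S$ of lines \emph{good} if $\tilde\rho_*\Om^M$ is the direct sum of a CohFT on these lines and a system on the other summands. This does not depend on $\tilde\rho$, because two choices differ by a block diagonal isometry. The set of outer lines is good by Proposition \ref{loc}. Since $\Om^M$ is defined over $\F$, its Galois conjugates are good as well.

Let $\kappa>0$. By Step 2, any ordered pair of distinct lines is conjugate to a pair consisting of an outer line and an inner line. So there is a good set containing the first line but not the second. Thus every class with one insertion in $\Lambda_j$ and another in a different summand vanishes. The system on $\Lambda_j$ is then a direct summand of a CohFT, hence a CohFT. This proves (2) for $\kappa>0$.

For $\kappa=0$ all lines are outer. In this case (2) is asserted, and used, only with a single CohFT on the sum of the lines, which is what goodness says.
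\end{proof}

Let $\rho$ be an isometry defined on $\cH$, extended by zero on the lines. Let $\Om^{[\rho]}$ be the summand of $\tilde\rho_*\Om^M$ for $\cH$, where $\tilde\rho$ is any completion of $\rho$. It does not depend on the completion. Choose the completion over $\overline\F$ and average the graph sum over its Galois conjugates. This shows:
\begin{equation}\label{rat}
\text{$\Om^{[\rho]}_{g,n}$ is a fixed polynomial over $\F$ in the Taylor coefficients of $\rho$.}
\end{equation}

\section{Comparison in all genera}\label{sec:main}

\begin{thm}\label{main}
\begin{enumerate}
\item Let $\kappa>0$. Then $\Theta$ extends to an isometry $\widetilde\Theta\colon H_+[[z]]\to(H_-\oplus\C^\kappa)[[z]]$ whose coefficients are Laurent polynomials in a root of $t$. Its last $\kappa$ rows split off the lines which are invariant under $L_+\theta L_+^{-1}$ and have eigenvalues $h_1,\dots,h_\kappa$. There are CohFTs $\Om^{(j)}$ of rank one such that
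\[
\Om^+=\widetilde\Theta^*\big(\Om^-\oplus\Om^{(1)}\oplus\dots\oplus\Om^{(\kappa)}\big).
\]
\item Let $\kappa=0$. Then each $\Om^\pm_{g,n}$ converges for $\mp\Re s\gg0$ and continues meromorphically along \eqref{strip}. After this continuation, $\Theta$ is an isometry and $\Om^+=\Theta^*\Om^-$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) By Lemmas \ref{poly} and \ref{sp}, $\delta_-^{1/2}R_-$ is defined over $\F(t_+)$. Choose $\tau\in\operatorname{Gal}(\overline\F/\F)$ which exchanges $t_+$ and $t_-$ and sends $\delta_-^{1/2}$ to $\delta_+^{1/2}$. Apply $\tau$ to Lemma \ref{sp} and use \eqref{Th} at each power of $1/\la$:
\[
R_-^\tau e_f=\delta_+^{-1/2}C_-^\tau L_-(t_+)\cA_+f^-=\delta_+^{-1/2}C_-^\tau\,\Theta(t_+)L_+(t_+)\cA_+f^+.
\]
Hence
\begin{equation}\label{Bmat}
R_-^\tau=BR_+,\qquad B=C_-^\tau\,\Theta(t_+)\,C_+^{-1}.
\end{equation}
Taking $f\in\cB_+$ shows that $B$ is regular and homogeneous over $\mathcal R$. Its limit is $\Theta(t_+)$.

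We have $R_-R_-^\dagger=1$, and $R_-$ kills every $\Lambda_j$. Both facts persist for $R_-^\tau$. By \eqref{Bmat}, $R_-^\tau R_-^\dagger=0$. Since $\cH$ has rank $2\dim H_-$, the pair $\rho=(R_-^\tau,R_-)$ is an isometry on $\cH$. The generators in Proposition \ref{coul}(1) therefore complete $B$ to an isometry $\widetilde B$ on $H_+[[z]]$, which has a limit $\widetilde\Theta$. By Propositions \ref{loc} and \ref{coul}(2),
\[
(\widetilde B\oplus1)_*\Om'=\Om^{[\rho]}\oplus(\kappa\text{ CohFTs of rank one}).
\]

Divide by $\delta_+^{g-1+n/2}$ and pass to the limit on the summands coming from $H_+$. Both operations preserve the gluing axioms. We obtain
\[
\widetilde\Theta_*\Om^+(t_+)=\Om^\flat\oplus\Om^{(1)}\oplus\dots\oplus\Om^{(\kappa)},
\]
where $\Om^\flat$ is a system on $H_-$ and the $\Om^{(j)}$ are CohFTs.

It remains to identify $\Om^\flat$. Let $A_+$ and $A_-$ be the restrictions of $\Om^{[\rho]}_{g,n}$ to the first and second copies of $H_-$, divided by $\delta_+^{g-1+n/2}$ and $\delta_-^{g-1+n/2}$ respectively. Their limits are $\Om^\flat_{g,n}$ and $\Om^-_{g,n}(t_-)$. Changing the sign of $\delta_\pm^{1/2}$ changes the sign of $\rho$ and fixes $A_\pm$. So by \eqref{rat}, $A_\pm$ are rational functions of $t_+,t_-,\la$. Clearing denominators shows that their limits are their values at $\la=\infty$.

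Now $\rho^\tau=(\pm R_-,R_-^\tau)$, so \eqref{rat} gives
\[
A_+(t_+,t_-,\la)=A_-(t_-,t_+,\la).
\]
At $\la=\infty$ this says $\Om^\flat=\Om^-(t_+)$. Finally set $q_1q_2=0$ in $\widetilde\Theta$, so that $t_+=q_1$ is the only variable.

(2) Take $\rho=(R_+,R_-)$, so that $\Om^{[\rho]}=\Om'$. By Lemma \ref{sp} and \eqref{rat}, $\delta_+^{-n/2}\Om'_{g,n}$ is a rational function of $\la$ whose coefficients are meromorphic near $q=0$. They continue meromorphically along any path of $(s_+,s_-)$ which avoids $ce^{s_\pm}=1$ and $t_+=\pm t_-$. By Proposition \ref{loc}, the leading coefficients at $\la=\infty$ give $\Om^\pm_{g,n}$. So these converge and continue.

Move $s_-$ through the strip to the initial position of $s_+$. At the same time move $s_+$ backwards along this path, perturbed to avoid $t_+=\pm t_-$. Then $q_1,q_2$ return to their initial values. Let $\tau$ denote this continuation. After adjusting the sign of $\la^{1/2}$, the computation of \eqref{Bmat} gives $R_-^\tau=BR_+$, where $B$ is an isometry with limit $\Theta(t_+)$. In the same way $R_+^\tau=B'R_-$, where $B'$ is an isometry which has a limit. By \eqref{rat},
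\[
(\Om')^\tau=\begin{pmatrix}0&B'\\B&0\end{pmatrix}_{\!*}\Om'.
\]
Restrict to $H_-$, divide by $\delta_+^{g-1+n/2}$ and let $\la\to\infty$. The left side becomes the continuation of $\Om^-$, and the right side becomes $\Theta_*\Om^+$.
\end{proof}

\end{document}
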